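\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=6em]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OS}{\mathcal{O}_S}
\newcommand{\OSbar}{\overline{\mathcal{O}}_S}
\newcommand{\Kbar}{\overline{K}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Unit equations in bounded degree}
\author{Claude}
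\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that integral points of degree at most $d$ on the complement of more than $d(n+1)$ hyperplanes in general position in $\PP^n$ lie on finitely many hyperplanes, and that the number $d(n+1)$ is optimal for all $n$ and $d$. For $d=1$ this is the unit equation theorem. We also obtain a finiteness theorem for norm form equations in algebraic integers of bounded degree, and the optimal form of Borel's theorem for algebroid curves.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and $S$ a finite set of places of $K$ containing the archimedean ones. We extend the unit equation theorem to points of bounded degree as follows.

\begin{theorem}\label{thm:main}
Let $X\subseteq \PP^{q-1}$ be a closed subvariety over $K$ such that at most $m$ of the coordinates $x_1,\dots,x_q$ vanish at any point of $X(\Kbar)$. Let $d$ and $t$ be positive integers with
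\begin{equation}\label{eq:main}
q>d(m+t).
\end{equation}
Then there is a finite set $\Sigma\subset\Kbar^\times$ with the following property. For every $\Gal(\Kbar/K)$-stable set $\mathcal P$ of at most $d$ unit points\footnote{A \emph{unit point} is a point of $X(\Kbar)$ whose coordinates are non-zero and have all their ratios in $\OSbar^\times$. Here $\OSbar$ is the integral closure in $\Kbar$ of the ring $\OS$ of $S$-integers.} of $X$, there is a set $I$ of $t+1$ indices such that $(x_i/x_j)(P)\in\Sigma$ for all $i,j\in I$ and all $P\in\mathcal P$.
\end{theorem}

The first consequence determines how many hyperplanes must be removed from $\PP^n$ to force the integral points of degree at most $d$ to be linearly degenerate. Linear forms in $n+1$ variables, or the hyperplanes they define, are in \emph{general position} if any $n+1$ of them are linearly independent.

\begin{corollary}\label{cor:hyperplanes}
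Let $n$ and $d$ be positive integers.
\begin{enumerate}
\item Let $\ell_1,\dots,\ell_q$ be linear forms on $\PP^n$ over $K$ in general position, with $q>d(n+1)$. Every $S$-integral set of points of degree at most $d$ over $K$ on the complement of $\ell_1\cdots\ell_q=0$ is contained in finitely many hyperplanes of the form $\ell_i=c\ell_j$, with $i\neq j$ and $c\in\Kbar^\times$.
\item There are $d(n+1)$ hyperplanes in general position in $\PP^n_\Q$ whose complement contains, for a suitable $S$, an $S$-integral set of points of degree at most $d$ that lies in no finite union of hyperplanes.
\end{enumerate}
\end{corollary}

When the Galois group permutes the hyperplanes primitively, the same bound gives finiteness.

\begin{corollary}\label{cor:norm}
Let $F\in K[X_0,\dots,X_n]$ be a product of $q>d(n+1)$ linear forms over $\Kbar$ in general position, and suppose that $\Gal(\Kbar/K)$ acts primitively on the $q$ hyperplanes. Then for each $c\in K^\times$ the equation
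\[
F(\mathbf x)=c,\qquad \mathbf x\in\OSbar^{\,n+1},\qquad [K(\mathbf x):K]\le d,
\]
has finitely many solutions.
\end{corollary}

\begin{proof}
Write $F=a\ell_1\cdots\ell_q$, where the first non-zero coefficient of each $\ell_j$ is $1$, so that the Galois group permutes the $\ell_j$. Enlarge $S$ until $a$ and $c$ are units and the $\ell_j$ have coefficients in $\OSbar$. For a solution $\mathbf x$, every $\ell_j(\mathbf x)$ is then a unit.

Embed $\PP^n$ in $\PP^{q-1}$ by the $\ell_j$, over the field generated by their coefficients. Apply Theorem~\ref{thm:main} over that field with $m=n$ and $t=1$, taking for $\mathcal P$ the points given by the $K$-conjugates of $\mathbf x$. We may assume that $\Sigma$ is stable under inversion and under $\Gal(\Kbar/K)$. Join two distinct indices $i,j$ by an edge if $\ell_i(\mathbf x')/\ell_j(\mathbf x')\in\Sigma$ for every $K$-conjugate $\mathbf x'$ of $\mathbf x$. This graph has an edge and is Galois invariant, so it is connected by primitivity. Hence all ratios $\ell_i(\mathbf x)/\ell_j(\mathbf x)$ lie in a finite set independent of $\mathbf x$. This leaves finitely many points of $\PP^n$, and each of them gives at most $q$ solutions.
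\end{proof}

The geometric half of the proof of Theorem~\ref{thm:main} also settles the corresponding problem for algebroid curves.

\begin{theorem}\label{thm:algebroid}
Let $\mathcal R$ be a connected Riemann surface with a proper holomorphic map $\pi:\mathcal R\to\C$ of degree $d$. Let $\psi:\mathcal R\to\PP^n(\C)$ be a holomorphic map omitting $q$ hyperplanes $\ell_j=0$ in general position. If $q>d(n+1)$, then $(\ell_i/\ell_j)\circ\psi$ is constant for some $i\ne j$. For all $n$ and $d$ there is an example with $q=d(n+1)$ in which $\psi(\mathcal R)$ lies in no hyperplane.
\end{theorem}

\section{Comparison with existing results}

\subsection{Comparing \texorpdfstring{Corollary~\ref{cor:hyperplanes}}{Corollary 1.2}}\label{sec:compare}

For $d=1$, part (1) is the unit equation theorem of Evertse \cite{Eve84} and van der Poorten and Schlickewei \cite{vdPS91}. For $n=1$ it says that $\PP^1$ minus $2d+1$ points has finitely many integral points of degree at most $d$. This is the counterpart for integral points of Wirsing's theorem \cite{Wir71}; see \cite{Lev16} for arbitrary curves. The first case beyond these two was studied by Levin. Below, $m_{L,S}$ is the proximity function of $L$ and $h$ is the absolute logarithmic height.

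\begin{theorem}[\cite{Lev14}]\label{thm:levin}
Let $L_1,\dots,L_q\subset\PP^2$ be lines over $K$ in general position and let $\varepsilon>0$. All points $P$ of degree at most $2$ over $K$ outside a finite union of lines satisfy
\[
\sum_{j=1}^q m_{L_j,S}(P)<\Bigl(\frac{15}{2}+\varepsilon\Bigr)h(P).
\]
\end{theorem}

On an integral set the left-hand side is $q\,h(P)+O(1)$, so eight lines force linear degeneracy. Levin conjectures that $15/2$ can be replaced by $6$, which would lower eight to seven. Corollary~\ref{cor:hyperplanes} gives seven, and it gives the optimal number in every other dimension and degree, with no condition on the fields generated by the points. It concerns integral points only. We do not prove a height inequality with constant $d(n+1)$, and our results are ineffective.

For general $n$ and $d$ the usual approach is to pass to $\Sym^d\PP^n$, as in \cite{Lev09,Lev14}. There the hyperplanes become $q$ linearly equivalent divisors, of which at most $dn$ pass through any point. The known results on rational integral points in this situation, see \cite{NW02,Lev09}, show that the Zariski closure of the points in Corollary~\ref{cor:hyperplanes}(1) has dimension at most $dn/(q-dn)$. So for $q>d(n+1)$ the points were known not to be Zariski dense. However, a bound on the dimension does not control the degrees of the components, and it gives linear degeneracy only when it gives finiteness, for $q>2dn$. One can also apply inequalities for divisors in subgeneral position \cite{HL,NC26} to subvarieties of the symmetric power. The best constant possible for such an inequality in dimension $r$ is Nochka's, here $2dn-r+1$, which for curves is again $2dn$.

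If exceptional sets of higher degree are allowed, Levin's General Siegel-type Conjecture \cite{Lev09} predicts degeneracy as soon as $q>n+2d-1$. Part (2) shows that for $n,d\ge2$ the threshold for linear degeneracy is strictly larger than this.

\subsection{Comparing \texorpdfstring{Corollary~\ref{cor:norm}}{Corollary 1.3}}

The basic example is the norm form
\[
F=N_{K(\theta)/K}(X_0+\theta X_1+\dots+\theta^nX_n),
\]
where $K(\theta)/K$ has degree $q$ and no proper intermediate field. Its factors are in general position by Vandermonde's determinant. For solutions in $\Z$, finiteness for $q>n+1$ is part of Schmidt's theory of norm form equations \cite{Sch72}. For solutions of degree at most $d$, the argument recalled in Section~\ref{sec:compare} requires $q>2dn$. Corollary~\ref{cor:norm} agrees with that bound for $n=1$ and improves it for every $n\ge2$, by a factor that tends to $2$.

\subsection{Comparing \texorpdfstring{Theorem~\ref{thm:algebroid}}{Theorem 1.4}}

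The case $d=1$ is Borel's theorem \cite{Bor97}. The case $n=1$ is the theorem of R\'emoundos \cite{Rem06} that a non-constant $d$-valued algebroid function omits at most $2d$ values. For a linearly non-degenerate $\psi$, the Second Main Theorem on finite covers of $\C$ (see Stoll \cite{Sto83}) together with the ramification estimate for $\pi$ gives
\[
q\le n+1+n(n+1)(d-1),
\]
while the symmetric power gives $q\le 2dn$. Both bounds exceed $d(n+1)$ whenever $n,d\ge 2$.

\section{Background}

A set of $\Kbar$-points of an affine variety is \emph{$S$-integral} if for each regular function $f$ there is a constant $c\ne0$ such that $cf$ takes values in $\OSbar$ on the set. The absolute values of $K$ are normalised so that the product formula holds and $h(a)=\sum_v\log^+|a|_v$. We write $H=\exp h$.

\begin{theorem}[Subspace Theorem, {\cite[Cor.~7.2.5]{BG06}}]\label{thm:subspace}
For each $v\in S$ let $L_{v,1},\dots,L_{v,N}$ be linearly independent linear forms over $K$ in $N$ variables, and let $\varepsilon>0$. The non-zero $\mathbf x\in\OS^N$ with
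\[
\prod_{v\in S}\prod_{i=1}^N|L_{v,i}(\mathbf x)|_v<H(\mathbf x)^{-\varepsilon}
\]
lie in finitely many proper subspaces of $K^N$.
\end{theorem}

\begin{theorem}[Laurent \cite{Lau84}]\label{thm:laurent}
An irreducible closed subvariety of $\mathbb G_{m,\Kbar}^N$ in which the points with coordinates in $\OS^\times$ are Zariski dense is a translate of a subtorus.
\end{theorem}

The next statement is needed only for Theorem~\ref{thm:algebroid}. It combines the Main Theorem of Noguchi, Winkelmann and Yamanoi with the logarithmic Bloch--Ochiai theorem and \cite[Thms.~26 and 27]{Kaw81}, all of which are stated in \cite[\S\S1--2]{NWY07}.

\begin{theorem}[\cite{NWY07}]\label{thm:nwy}
Let $U$ be an irreducible complex variety with a finite morphism to a torus, and suppose that there is a holomorphic map $\C\to U$ with Zariski dense image. Then the image $T$ of $U$ is a translate of a subtorus, and the normalisation of $U$ is a finite \'etale cover of $T$.
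\end{theorem}

The Lang--Vojta conjecture predicts the same conclusion when $U$ has a dense set of integral points. This is not known, and we work with a weaker property instead.

Let $\Omega$ be an algebraically closed field of characteristic zero and let $T=\Spec\Omega[M]$ be a torus. Each $u\in\Hom(M,\R)$ defines a valuation of $\Omega(T)$ by
\[
\val_u\Bigl(\sum_\mu c_\mu\chi^\mu\Bigr)=\min\{\langle u,\mu\rangle : c_\mu\ne0\}.
\]
Let $U$ be an irreducible variety with a finite surjective morphism to $T$. A function $f\in\Omega[U]$ has a minimal polynomial over $\Omega(T)$ of the form
\begin{equation}\label{eq:minpoly}
\Phi=Y^D+A_1Y^{D-1}+\dots+A_D,\qquad A_i\in\Omega[M].
\end{equation}
The \emph{$u$-values} of $f$ are the valuations of the roots of $\Phi$ under an extension of $\val_u$ to a splitting field. They do not depend on the extension. For $w\in\R$, the Newton polygon shows that
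\begin{equation}\label{eq:newton}
\text{all $u$-values of $f$ are at least $w$}\iff \val_u(A_i)\ge iw\ \text{ for all } i.
\end{equation}

\begin{definition}\label{def:rigid}
A function $f\in\Omega[U]$ is \emph{semibounded} if for every $u\in\Hom(M,\R)$ at least one $u$-value of $f$ is non-negative. The cover $U\to T$ is \emph{rigid} if every semibounded function is constant.
\end{definition}

We use the same terms for a translate of a subtorus, which we identify with the subtorus by choosing a base point.

Finally we recall some toric geometry, see \cite[Ch.~2--3]{CLS11}. Let $G\subset\PP^{q-1}$ be the torus on which all the coordinates $y_1,\dots,y_q$ are non-zero, and let $T=\Spec\Omega[M]$ be a translate of a subtorus of $G$. On $T$ we have $y_j/y_1=c_j\chi^{\mu_j}$, where $c_j\in\Omega^\times$ and the $\mu_j$ generate $M$. Let $\Delta$ be the convex hull of the $\mu_j$. The normalisation of the closure of $T$ in $\PP^{q-1}$ is the toric variety $T_\Delta$, and the following hold.
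\begin{itemize}
\item[(T1)] Each vertex $\beta$ of $\Delta$ gives a point $e_\beta\in T_\Delta$, and $y_j(e_\beta)\ne0$ if and only if $\mu_j=\beta$.
\item[(T2)] Each edge $[\beta,\beta']$ of $\Delta$ gives an irreducible curve through $e_\beta$ and $e_{\beta'}$. On this curve $y_j$ vanishes identically unless $\mu_j\in[\beta,\beta']$.
\item[(T3)] If $u$ attains its minimum over $\Delta$ at the vertex $\beta$, then $e_\beta$ lies on the centre of $\val_u$, regarded as a closed subvariety of $T_\Delta$.
\end{itemize}
For (T3), note that $\val_u$ is non-negative on the coordinate ring of the affine chart of $e_\beta$. An element of positive valuation in that ring has no constant term, so it vanishes at $e_\beta$.

\section{Proof of \texorpdfstring{Theorem~\ref{thm:main}}{Theorem 1.1}}

We regard the sets $\mathcal P$ as rational points of a symmetric power of $X$. By Theorem~\ref{thm:laurent}, the components of their Zariski closure are compactifications of finite covers of tori. Proposition~\ref{prop:arith} shows that these covers are rigid, and Proposition~\ref{prop:geom} deduces the theorem from rigidity by counting vanishing coordinates.

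The use of the Subspace Theorem in the first proposition follows Corvaja and Zannier \cite{CZ04} and Evertse and Ferretti \cite{EF02}. Step~2 amounts to computing the Chow weight of a hypersurface, and Step~3 is close in spirit to the dominant root theorems of \cite{CZ05}.

\begin{proposition}\label{prop:arith}
Let $U$ be a geometrically irreducible variety over $K$ with a finite surjective morphism to a split torus $T=\Spec K[M]$. Suppose that the points $z\in U(K)$ with $\chi^\mu(z)\in\OS^\times$ for all $\mu\in M$ are Zariski dense. Then $U_{\Kbar}\to T_{\Kbar}$ is rigid.
\end{proposition}

\begin{proof}
Suppose that $f$ is semibounded and not constant, with minimal polynomial \eqref{eq:minpoly}. After enlarging $K$ and $S$ we may assume that $f$ is defined over $K$ and that $A_i\in\OS[M]$. Let $M'\subseteq M$ be the subgroup generated by the exponents that occur in the $A_i$. It is non-zero because $f$ is not constant. Identify $M'$ with $\Z^r$, and let $\tau_1,\dots,\tau_r$ be the corresponding characters. The $u$-values of $f$ depend only on the restriction of $u$ to $M'$, and every element of $\Hom(M',\R)$ extends to $M$. So from now on we take $u\in\Hom(M',\R)=\R^r$.

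We will also use the regular function
\[
g=A_D/f=-(f^{D-1}+A_1f^{D-2}+\dots+A_{D-1}).
\]
Its minimal polynomial is $Y^D\Phi(A_D/Y)/A_D$, which again has coefficients in $\OS[M']$.

\smallskip\noindent\emph{Step 1: passing to limits.}
Since $\Kbar$ is countable, we can choose a sequence $(z_k)$ among the given points with only finitely many terms in any proper closed subset of $U_{\Kbar}$. Put $h_k=\sum_i h(\tau_i(z_k))$. Northcott's theorem gives $h_k\to\infty$.

For large $k$ the numbers $f(z_k)$ and $g(z_k)$ are non-zero $S$-integers. Their monic equations show that the logarithms of their absolute values at the places of $S$ are bounded above by a constant times $h_k$. The product formula then gives a lower bound of the same order. After passing to a subsequence, the limits
\[
w_v(\phi)=\lim_{k\to\infty}\frac{-\log|\phi(z_k)|_v}{h_k}
\]
therefore exist in $\R$ for all $v\in S$ and $\phi\in\{f,g,\tau_1,\dots,\tau_r\}$. Put $u_v=(w_v(\tau_1),\dots,w_v(\tau_r))$. As the $\tau_i(z_k)$ are $S$-units,
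\begin{equation}\label{eq:sum}
\sum_{v\in S}u_v=0\qquad\text{and}\qquad\sum_{v\in S}\|u_v\|_1=2.
\end{equation}

\smallskip\noindent\emph{Step 2: for each $v\in S$, all $u_v$-values of $f$ are at least $w_v(f)$.}
Choose an integer $B\ge1$ such that $\|\mu\|_\infty\le B$ for all exponents $\mu$ that occur in the $A_i$. For $N\ge0$ put
\[
\Lambda_N=\{(\mu,j)\in\Z^r\times\Z : 0\le j\le N,\ \|\mu\|_\infty\le B(N-j)\}.
\]
The number $\lambda_N=\#\Lambda_N=\sum_{i=0}^N(2Bi+1)^r$ is a polynomial in $N$. The set $\Lambda_N$ is symmetric in $\mu$, and exactly $\lambda_{N-i}$ of its elements have $j\ge i$. Hence
\begin{equation}\label{eq:barycentre}
\sum_{e\in\Lambda_N}e=(0,\ \lambda_0+\dots+\lambda_{N-1}).
\end{equation}
Let $R_N$ be the $K$-span of the monomials $\tau^\mu Y^j$ with $(\mu,j)\in\Lambda_N$. We have $\Phi\in R_D$ and $R_DR_{N-D}\subseteq R_N$. Fix $N\ge D$ and put $V=R_N/\Phi R_{N-D}$, a space of dimension $\lambda_N-\lambda_{N-D}$.

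Choose any translation-invariant total order on $\Z^{r+1}$, and let $e$ be the least exponent occurring in $\Phi$. The least exponent of a non-zero element of $\Phi R_{N-D}$ lies in $e+\Lambda_{N-D}$. So the monomials with exponents in
\[
\mathcal B(e)=\Lambda_N\setminus(e+\Lambda_{N-D})
\]
are linearly independent in $V$, and by counting they form a basis.

An order in which larger $j$ comes first gives $e=(0,D)$, and the basis then consists of the monomials of $R_N$ with $j<D$. Substituting $Y=f$ turns these into linearly independent functions on $U$, because $\Phi$ is the minimal polynomial of $f$. Let $\mathbf x_k$ be the vector of their values at $z_k$. Its entries lie in $\OS$ and its logarithmic height is $O(h_k)$. By the choice of $(z_k)$, no proper subspace contains $\mathbf x_k$ for infinitely many $k$.

For $v\in S$ give $(\mu,j)$ the weight $\langle u_v,\mu\rangle+jw_v(f)$. Order $\Z^{r+1}$ by weight, breaking ties lexicographically. Let $e_v$ be the least exponent of $\Phi$ in this order, and let $\omega_v$ be its weight. By \eqref{eq:barycentre}, the total weight of $\mathcal B(e_v)$ is
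\[
W_v=(\lambda_{N-D}+\dots+\lambda_{N-1})\,w_v(f)-\lambda_{N-D}\,\omega_v.
\]
The values at $z_k$ of the monomials of this basis are $L_{v,i}(\mathbf x_k)$, for linearly independent linear forms $L_{v,i}$ over $K$ that do not depend on $k$. Thus
\[
\log\prod_{v\in S}\prod_i|L_{v,i}(\mathbf x_k)|_v=-\Bigl(\sum_{v\in S}W_v+o(1)\Bigr)h_k.
\]
Theorem~\ref{thm:subspace} now forces $\sum_vW_v\le0$. Dividing by $\lambda_{N-D}$ and letting $N\to\infty$, we obtain
\[
\sum_{v\in S}\bigl(Dw_v(f)-\omega_v\bigr)\le0.
\]
Each summand is non-negative, since $Y^D$ occurs in $\Phi$. So $\omega_v=Dw_v(f)$ for every $v\in S$. This means that $\val_{u_v}(A_i)\ge iw_v(f)$ for all $i$, and Step~2 follows from \eqref{eq:newton}.

\smallskip\noindent\emph{Step 3: all $u_v$-values of $f$ are equal.}
Step~2 did not use semiboundedness, so it applies to $g$ as well. The triangle inequality for $A_D(z_k)=f(z_k)g(z_k)$ gives
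\[
w_v(f)+w_v(g)\ge\val_{u_v}(A_D).
\]
If $\xi$ is a $u_v$-value of $f$, then $\val_{u_v}(A_D)-\xi$ is a $u_v$-value of $g$. Therefore
\[
w_v(f)\le\xi\le\val_{u_v}(A_D)-w_v(g)\le w_v(f).
\]

\smallskip\noindent\emph{Step 4: conclusion.}
Since $f$ is semibounded, Step~3 shows that all its $u_v$-values are non-negative. By \eqref{eq:newton}, every exponent $\mu$ occurring in some $A_i$ satisfies $\langle u_v,\mu\rangle\ge0$ for all $v\in S$. By the first equation in \eqref{eq:sum} these numbers are all zero. Such exponents generate $M'$, so $u_v=0$ for all $v$. This contradicts the second equation in \eqref{eq:sum}.
\end{proof}

For the geometric part, let $X\subseteq\PP^{q-1}_\Omega$ be a closed subvariety with at most $m$ vanishing coordinates at each point, and assume $q>dm$. Define
\[
\nu:\Sym^dX\to\PP^{q-1},\qquad P_1+\dots+P_d\mapsto(y_1:\dots:y_q),\qquad y_j=\prod_{l=1}^dx_j(P_l).
\]
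This is a morphism, because at most $dm$ of the $y_j$ vanish at any point. It is finite, because $\mathcal O(1)$ pulls back to the ample bundle $\mathcal O(1,\dots,1)$ on $X^d$.

Let $Z\subseteq\Sym^dX$ be an irreducible closed subvariety such that $Z^\circ=Z\cap\nu^{-1}(G)$ is non-empty. Call two indices $i$ and $j$ \emph{$Z$-equivalent} if $x_i/x_j$ takes only finitely many values on the points that occur in cycles of $Z^\circ$. This is an equivalence relation.

\begin{proposition}\label{prop:geom}
Suppose that $T=\nu(Z^\circ)$ is a translate of a subtorus of $G$ and that $Z^\circ\to T$ is rigid. If every $Z$-equivalence class has at most $t$ elements, then $q\le d(m+t)$.
\end{proposition}

\begin{proof}
If $Z$ is a point, then all indices are equivalent and $q\le t$. So assume $\dim Z\ge1$. Let $\mu_j$ and $\Delta$ be attached to $T$ as in Section~3, and let $s\ge2$ be the number of vertices of $\Delta$.

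Choose an irreducible subvariety $Z'\subseteq X^d$ that maps onto $Z$, and a finite Galois extension $E$ of $\Omega(T)$ containing $\Omega(Z')$. Let $\Gamma$ be its Galois group, and let $\widetilde Z$ be the normalisation of $T_\Delta$ in $E$. Since $Z'$ and $T_\Delta$ are both finite over $\nu(Z)$, the variety $\widetilde Z$ is also the normalisation of $Z'$ in $E$. This gives morphisms $P_1,\dots,P_d:\widetilde Z\to X$. The group $\Gamma$ acts transitively on every fibre of $\widetilde Z\to T_\Delta$. We write $\mathcal F_\beta$ for the set of points above $e_\beta$.

For $p\in\widetilde Z$ put
\[
\kappa_j(p)=\#\{l : x_j(P_l(p))=0\}.
\]
This number is positive exactly when $y_j$ vanishes at $p$, and $\sum_j\kappa_j(p)\le dm$ by the hypothesis on $X$. Let $\overline\kappa_j(\beta)$ be the average of $\kappa_j$ over $\mathcal F_\beta$. Summing over the vertices $\beta$ gives
\begin{equation}\label{eq:upper}
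\sum_{j=1}^q\sum_\beta\overline\kappa_j(\beta)\le s\,dm.
\end{equation}
If $\mu_j$ is not a vertex, then $\sum_\beta\overline\kappa_j(\beta)\ge s$ by (T1). For a vertex $\alpha$ put $J_\alpha=\{j:\mu_j=\alpha\}$. We will show that
\begin{equation}\label{eq:lower}
\sum_{j\in J_\alpha}\sum_\beta\overline\kappa_j(\beta)\ge s\cdot\#J_\alpha-dt.
\end{equation}
Adding these lower bounds and comparing with \eqref{eq:upper} gives $sq-s\,dt\le s\,dm$, as required.

\smallskip\noindent\emph{Step 1: lifting a tree.}
Fix $\alpha$. The edge graph of $\Delta$ stays connected when $\alpha$ is removed. This is clear if $\Delta$ is a segment, and otherwise it follows from Balinski's theorem that the graph of an $r$-dimensional polytope is $r$-connected \cite{Bal61}. Choose a spanning tree of the remaining graph.

By a \emph{lift} we mean a family of points $p_\beta\in\mathcal F_\beta$, for $\beta\ne\alpha$, with the following property: for each edge $[\beta,\beta']$ of the tree, $p_\beta$ and $p_{\beta'}$ lie on an irreducible curve of $\widetilde Z$ that maps onto the curve of that edge. By the transitivity of $\Gamma$, such a curve passes through any prescribed point of $\mathcal F_\beta$, and it meets $\mathcal F_{\beta'}$. So a lift can be built one edge at a time. The translate of a lift by an element of $\Gamma$ is again a lift.

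Fix a lift, and call $j\in J_\alpha$ \emph{simple} if $\kappa_j(p_\beta)=1$ for all $\beta\ne\alpha$. For simple $j$ and $\beta\ne\alpha$ there is a unique $l$ with $x_j(P_l(p_\beta))=0$. We claim that $l$ does not depend on $\beta$. No edge of the tree contains $\alpha$, so by (T2) the product $y_j$ vanishes on the curve that joins two neighbouring points of the lift. This curve is irreducible, so a single factor $x_j\circ P_l$ vanishes along it, and hence at both points. The claim follows because the tree is connected. Write $l(j)$ for this index.

\smallskip\noindent\emph{Step 2: simple indices $i,j$ with $l(i)=l(j)$ are $Z$-equivalent.}
Put $l_0=l(i)$ and $\rho_l=(x_i/x_j)\circ P_l\in E^\times$. Since $\mu_i=\mu_j$, the product
\[
\rho_1\cdots\rho_d=y_i/y_j
\]
is a non-zero constant. Let $\beta\ne\alpha$. For $l\ne l_0$ neither $x_i$ nor $x_j$ vanishes at $P_l(p_\beta)$, so $\rho_l$ is a unit in the local ring of $p_\beta$. As the product is constant, $\rho_{l_0}$ is a unit there too. Choose also any point $p_\alpha\in\mathcal F_\alpha$. By (T1), all the $\rho_l$ are units at $p_\alpha$.

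Let $f$ be a coefficient of $\prod_l(Y-\rho_l)$. Being symmetric in the $P_l$, it is a regular function on $Z^\circ$. Viewed on $\widetilde Z$, it is regular at $p_\beta$ for every vertex $\beta$, including $\alpha$.

Given $u\in\Hom(M,\R)$, choose a vertex $\beta$ at which $u$ is minimal, and extend $\val_u$ to $E$. The centre of the extension on $\widetilde Z$ maps onto the centre of $\val_u$, so it meets $\mathcal F_\beta$ by (T3). After composing the extension with an element of $\Gamma$, we may assume that its centre contains $p_\beta$. It is then non-negative on $f$. Hence $f$ is semibounded, and so it is constant by rigidity. Thus $\prod_l(Y-\rho_l)$ has constant coefficients. All values of $x_i/x_j$ on the points occurring in cycles of $Z^\circ$ are roots of this polynomial, which proves Step~2.

\smallskip\noindent\emph{Step 3: averaging.}
By Step~2, each of the $d$ possible values of $l(j)$ is taken by at most $t$ simple indices. So at most $dt$ elements of $J_\alpha$ are simple. For $j\in J_\alpha$ and $\beta\ne\alpha$ we have $\kappa_j(p_\beta)\ge1$. Hence $\sum_{\beta\ne\alpha}\kappa_j(p_\beta)$ equals $s-1$ if $j$ is simple, and is at least $s$ otherwise. Every lift therefore satisfies
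\[
\sum_{j\in J_\alpha}\sum_{\beta\ne\alpha}\kappa_j(p_\beta)\ge s\cdot\#J_\alpha-dt.
\]
Apply this to the lifts $(\gamma p_\beta)_\beta$ and average over $\gamma\in\Gamma$. For each $\beta$, the point $\gamma p_\beta$ takes every value in $\mathcal F_\beta$ equally often. This gives \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\Kbar^\times$ as an increasing union of finite sets $\Sigma_k$. If the theorem is false, then for every $k$ there is a set $\mathcal P_k$ for which the conclusion fails with $\Sigma=\Sigma_k$. These sets are non-empty, and after passing to a subsequence they all have the same size. Since \eqref{eq:main} remains true when $d$ decreases, we may assume that this size is $d$. The sum of the points of $\mathcal P_k$ is then a $K$-rational point $z_k$ of $\Sym^dX$.

Let $Z$ be minimal among the closed subsets of $(\Sym^dX)_{\Kbar}$ that contain $z_k$ for infinitely many $k$, and discard the $z_k$ outside $Z$. By minimality, $Z$ is irreducible and the $z_k$ are dense in it. In particular $Z$ is defined over $K$. For all $i$ and $j$ we have
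\[
(y_i/y_j)(z_k)=\prod_{P\in\mathcal P_k}(x_i/x_j)(P)\in\OS^\times.
\]
So $T=\nu(Z^\circ)$ is a translate of a subtorus by Theorem~\ref{thm:laurent}. Take one of the $\nu(z_k)$ as its base point. Every character of the subtorus extends to $G$, so all characters of $T$ take values in $\OS^\times$ at the $z_k$. By Proposition~\ref{prop:arith}, the cover $Z^\circ\to T$ is rigid.

Proposition~\ref{prop:geom} and \eqref{eq:main} now give a set $I$ of $t+1$ indices that are $Z$-equivalent. The ratios $(x_i/x_j)(P)$, for $i,j\in I$ and $P\in\mathcal P_k$, then lie in a finite set independent of $k$. For large $k$ this set is contained in $\Sigma_k$, contrary to the choice of $\mathcal P_k$.
\end{proof}

\section{Proof of \texorpdfstring{Corollary~\ref{cor:hyperplanes}}{Corollary 1.2}}\label{sec:sharp}

Part (1): The functions $\ell_i/\ell_j$ are regular on the complement of the hyperplanes. After enlarging $S$ they all take values in $\OSbar$ on the given set, and hence in $\OSbar^\times$. Embed $\PP^n$ in $\PP^{q-1}$ by the $\ell_j$, and apply Theorem~\ref{thm:main} with $m=n$ and $t=1$ to the Galois orbits of the given points.

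Part (2): Identify linear forms on $\PP^n$ with polynomials in $x$ of degree at most $n$, by evaluating them on the rational normal curve $(1:x:\dots:x^n)$. Fix distinct $b_1,\dots,b_d\in\Q$, and put $a_i=b_i-\varepsilon$ for a small rational number $\varepsilon>0$. Consider the $d(n+1)$ forms
\begin{equation}\label{eq:forms}
\ell_{i,j}=(x-a_i)^j(x-b_i)^{n-j},\qquad 1\le i\le d,\quad 0\le j\le n.
\end{equation}

We first show that they are in general position when $\varepsilon$ is small enough. Choose subsets $J_i\subseteq\{0,\dots,n\}$ whose sizes $n_i$ add up to $n+1$. We have
\[
\ell_{i,j}=\sum_{l=0}^n\binom jl\varepsilon^l(x-b_i)^{n-l}.
\]
The matrix $\bigl(\binom jl\bigr)$ with $j\in J_i$ and $0\le l<n_i$ is invertible, since its determinant is a non-zero multiple of a Vandermonde determinant. So the span of the $\ell_{i,j}$ with $j\in J_i$ has a basis of the form
\[
(x-b_i)^{n-l}+O(\varepsilon),\qquad 0\le l<n_i.
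\]
It therefore suffices to check that the $n+1$ polynomials $(x-b_i)^{n-l}$ with $l<n_i$ are linearly independent. Let $\eta$ be a linear functional that kills them all. Then $b\mapsto\eta((x-b)^n)$ is a polynomial of degree at most $n$ with a zero of order at least $n_i$ at each $b_i$. So it vanishes identically, and $\eta=0$.

Fix such an $\varepsilon$, small enough that the $2d$ numbers $a_i,b_i$ are also distinct. Choose $S$ containing $\infty$ and $2$ such that these numbers are $S$-integers and their differences are $S$-units. Put
\[
\varphi(x)=\prod_{i=1}^d\frac{x-a_i}{x-b_i},
\]
and consider the points $(1:x:\dots:x^n)$ with $\varphi(x)=2^k$ for some $k\ge1$. They have degree at most $d$ over $\Q$. There are infinitely many of them, and a hyperplane contains at most $n$.

It remains to check integrality. Take a valuation of $\overline\Q$ above a prime outside $S$. If $x$ is not integral at this valuation, then all the $x-a_i$ and $x-b_i$ have the same value. If $x$ is integral, then at most one of them is a non-unit. Since $\varphi(x)$ is a unit, they are then all units. In both cases every ratio of two forms \eqref{eq:forms} is a unit. These ratios generate the ring of regular functions on the complement of the hyperplanes, so the points form an $S$-integral set. \qed

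\medskip
Repeating each form in \eqref{eq:forms} $t$ times gives an example with $m=nt$ and $q=d(m+t)$ in which the conclusion of Theorem~\ref{thm:main} fails. So \eqref{eq:main} is optimal whenever $m$ is a positive multiple of $t$.

\section{Proof of \texorpdfstring{Theorem~\ref{thm:algebroid}}{Theorem 1.4}}

Embed $X=\PP^n$ in $\PP^{q-1}$ by the $\ell_j$, so that $m=n$, and assume $q>d(n+1)$. The map $z\mapsto\psi_*\pi^*(z)$ from $\C$ to $\Sym^dX$ is continuous, and holomorphic away from the branch values of $\pi$. So it is holomorphic. Let $Z$ be the Zariski closure of its image. It is irreducible, and the image lies in $Z^\circ$.

By Theorem~\ref{thm:nwy}, $T=\nu(Z^\circ)$ is a translate of a subtorus, say $T=\Spec\C[M]$, and the normalisation of $Z^\circ$ is a connected finite \'etale cover of $T$. Such a cover is $\Spec\C[M'']$ for a lattice $M''$ containing $M$ with finite index. The conjugates of $f\in\C[M'']$ over $\C(T)$ are obtained by multiplying its coefficients by roots of unity, so all $u$-values of $f$ are equal to $\val_u(f)$. If this is non-negative for every $u$, then $f$ is constant. Hence $Z^\circ\to T$ is rigid.

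By Proposition~\ref{prop:geom} with $t=1$, there are $Z$-equivalent indices $i\ne j$. The holomorphic function $(\ell_i/\ell_j)\circ\psi$ then takes finitely many values. As $\mathcal R$ is connected, it is constant.

For the example with $q=d(n+1)$, take the forms \eqref{eq:forms} and the function $\varphi$ of Section~\ref{sec:sharp}, and put
\[
\mathcal R=\{(z,x)\in\C\times\PP^1(\C) : \varphi(x)=e^z\}.
\]
The second projection makes $\mathcal R$ an unramified covering of $\PP^1(\C)\setminus\{a_1,b_1,\dots,a_d,b_d\}$, namely the pullback of $\exp:\C\to\C^\times$ along $\varphi$. It is connected, because $\varphi$ sends a small loop around $a_1$ to a generator of $\pi_1(\C^\times)$. The first projection is proper of degree $d$. The map $\psi(z,x)=(1:x:\dots:x^n)$ omits all $d(n+1)$ hyperplanes. Its image is the rational normal curve minus $2d$ points, which lies in no hyperplane. \qed

\end{document}
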